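\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\title{The Hopkins--Smith lower bound via ramified Galois extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{rem}{Remark}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}[rem]{Theorem}
\newtheorem{lem}[rem]{Lemma}
\newtheorem{prop}[rem]{Proposition}
\newtheorem{cor}[rem]{Corollary}

\newcommand{\ints}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Syn}{\mathrm{Syn}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tot}{Tot}
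\DeclareMathOperator*{\colim}{colim}

\begin{document}

\maketitle

\begin{abstract}
Hopkins and Smith conjectured that the largest Adams--Novikov filtration occurring in the first $n$ $p$-local stable stems is $n^{1/2+o(1)}$. We prove the lower bound in this conjecture at every prime. The classes which realize it form a single $v_2$-periodic family. The proof combines the failure of the telescope conjecture with a lifting theorem for Galois extensions which keeps track of their ramification along $v_2=0$.
\end{abstract}

\section{Introduction}

In this paper we show that the stable homotopy groups of spheres contain elements of very high Adams--Novikov filtration. Fix a prime $p$, let $E_r^{s,t}$ be the Adams--Novikov spectral sequence of the $p$-local sphere, and put
$$g(n)=\max\{s : E_\infty^{s,s+i}\neq 0\text{ for some }i\le n\}.$$
The following statements hold at every prime and for every $\varepsilon>0$.
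\begin{itemize}
\item $g(n)\ge n^{1/2-\varepsilon}$ for all large $n$.
\item There is an arithmetic progression, independent of $\varepsilon$, such that for all large $n$ in it $\pi_n\sph$ has a nonzero element of filtration at least $n^{1/2-\varepsilon}$.
\item In a finite spectrum of type $2$, every $v_2$-periodic family killed by cyclotomic completion obeys the same lower bound.
\end{itemize}

The Adams--Novikov filtration is the descent filtration of $\sph\to M\mathrm{U}$. Rognes \cite{rog} regards this map as a Hopf--Galois extension, and Beardsley \cite{bea} factors it, through Ravenel's spectra $X(n)$, as a tower of versal algebras, each of which kills a nilpotent class. The function $g$ measures how slowly descent along this tower converges. Hopkins and Smith deduced from the nilpotence theorem \cite{dhs} that $g(n)=o(n)$; a proof is in \cite{matnil}. Their \emph{vanishing conjecture}, recorded as Conjecture 2.2 of \cite{burbig}, is that
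$$g(n)=n^{1/2+o(1)}.$$

The exponent comes from heuristics about the telescope conjecture. Ravenel \cite{ravvar} predicted that there are $v_2$-periodic families which are invisible to $K(2)$ and which climb along parabolas (cf.\ \cite{mrs} and Section 9 of \cite{bbbcx}). Burklund, Hahn, Levy and Schlank \cite{bhls} have since disproved the telescope conjecture. Their argument goes through algebraic $K$-theory and does not estimate filtrations, and we know of no published lower bound for $g(n)$ by a positive power of $n$. Our main result is the following, which appears below as Theorem \ref{sphere}.

\begin{thm*}
There are a finite spectrum $Z$ of type $2$, a $v_2$-self map $w$ of $Z$, a class $x\in\pi_*Z$ and a map $f\colon Z\to\sph$ such that the classes $fw^Nx\in\pi_*\sph$ are all nonzero. For every $\varepsilon>0$ and all large $N$, the class $fw^Nx$ has Adams--Novikov filtration at least $N^{1/2-\varepsilon}$.
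\end{thm*}

\begin{cor*}
At every prime, $\liminf_{n\to\infty}\log g(n)/\log n\ge 1/2$.
\end{cor*}

This is one half of the vanishing conjecture. We do not prove the upper bound, and our argument does not name the family explicitly.

Here is where the exponent comes from. The $T(2)$-local sphere has a tower of $\ints/p^k$-Galois extensions \cite{csy}, and \cite{bhls} implies that their Euler classes are not all zero. At height $2$, the Euler class of a fixed layer is divisible by roughly the $p^{2k}$-th power of the Euler class of the $k$-th layer. On the other hand, the $k$-th layer has poles of order roughly $p^{2k}$ along $v_2=0$. After clearing denominators one therefore expects filtration $p^{2k}$ in stem $p^{4k}$. Section \ref{parabolic} proves this estimate in finite spectra of type $2$. Section \ref{spheresec} shows that some such family survives to the sphere. This needs a separate argument, because Euler classes live in twisted degrees and because filtration can drop when a class is lifted to a lower cell.

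Several ingredients have older sources. Proposition \ref{lift} adapts the approximation method of Tougeron and Elkik \cite{elkik} to obstruction theory in the style of Goerss and Hopkins \cite{pv}. It is close in spirit to the lifting of Galois extensions from the $K(n)$-local to the $T(n)$-local sphere announced by Burklund, Clausen and Levy, which we do not use. The ramification estimate in Lemma \ref{lattice} is of the kind studied by Gross \cite{gross}. Section \ref{spheresec} uses the ghost lemma \cite{chr}, the $p$-adic interpolation of homotopy groups (cf.\ \cite{hms}), and the classical relation between the circle transfer and orientations of line bundles.

We fix some notation. We work with quasicategories and $\infty$-operads as in \cite{ha}. All spectra are $p$-local, $L$ is $T(2)$-localization, and $D$ is duality. We omit the suspensions which accompany multiplication by a homogeneous class. We freely use that any map between finite spectra of type $2$ intertwines suitable powers of given $v_2$-self maps \cite{hs}. Filtrations are indexed by the natural numbers, are written $X^0\leftarrow X^1\leftarrow\cdots$ or $X_0\to X_1\to\cdots$, and are multiplied by Day convolution.

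Let $f\colon P\to\one$ be a map to the unit of a presentably symmetric monoidal stable quasicategory. The \emph{versal $\E_m$-algebra of characteristic $f$} \cite{acb,bea} is the pushout of the two algebra maps $Fr_{\E_m}(P)\to\one$ adjoint to $f$ and $0$. It maps to every $\E_m$-algebra in which $f$ is null. Placing $P$ in filtration one gives it an increasing multiplicative filtration. The zeroth stage is $\one$, the first is the cofiber of $f$, and the associated graded is $Fr_{\E_m}(\Sigma P)$. Finally, for a ring $F$, we say $f$ is \emph{divisible by $f'\colon P'\to\one$ over $F$} if $P\to\one\to F$ lifts along $f'\wedge F$. This relation is transitive and compatible with smash products of maps.

\section{Parabolic Families}\label{parabolic}

We begin by recalling the objects which appear in the theorem.

Carmeli, Schlank and Yanovski \cite{csy} construct faithful $(\ints/p^i)^\times$-Galois extensions $L\sph[\omega_{p^i}]$ of $L\sph$. Their $K(2)$-localizations are classified by a surjection from the Morava stabilizer group to $\ints_p^\times$. Taking fixed points for the torsion subgroup of $\ints_p^\times$ gives a tower
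$$L\sph\to R_1\to R_2\to\cdots$$
in which $R_k$ is a faithful Galois extension with group $G_k\cong\ints/p^k$. We put $J_k=\fib(L\sph\to R_k)$.

A \emph{Moore ring} is an $\E_2$-ring whose underlying spectrum is a generalized Moore spectrum $F=\sph/(p^i,v_1^j)$. By \cite{burmoore} these exist for arbitrarily large $i$ and, given $i$, for arbitrarily large $j$. Thus for each finite $Z$ of type $2$ there is a Moore ring $F$ such that $Z\to Z\wedge F$ has a retraction. We fix $v\in\pi_*F$ whose Hurewicz image in
$$O=BP_*/(p,v_1)$$
is $v_2^d$, with $d\ge1$. Then $LF=v^{-1}F$.

Let $\Syn$ be the quasicategory of $BP$-synthetic spectra \cite{pst}. It receives a lax symmetric monoidal functor $\nu$ from spectra, which preserves cofiber sequences that are short exact on $BP$-homology. Inverting $\tau\colon\Sigma\nu\sph^{-1}\to\one$ gives a symmetric monoidal left inverse to $\nu$. There is a $t$-structure, compatible with the smash product, whose heart is the category of $BP_*BP$-comodules, and $\nu X/\tau\simeq BP_*X$. We write $\pi_i^\heartsuit$ for its homotopy objects, and regard $O$ as a commutative algebra in $\Syn$. For finite $X$, the image of
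$$\pi_{n,n+s}\nu X=[\Sigma^{-s}\nu\sph^{n+s},\nu X]\longrightarrow\pi_nX$$
is the subgroup of Adams--Novikov filtration at least $s$ (Section 9 of \cite{bhs}).

\begin{thm}\label{growth}
Let $F$ be a Moore ring and let $\phi\colon P\to F$ be a map from a finite spectrum which becomes null in $R_{k_0}\wedge F$ for some $k_0$. For every $\varepsilon>0$ and all large $N$, the map
$$v^N\cdot(\nu\phi)^2\colon\nu P\wedge\nu P\to\nu F$$
is divisible by $\tau^{s}$, where $s=\lceil N^{1/2-\varepsilon}\rceil$.
\end{thm}

\begin{cor}\label{family}
Let $Z$ be a finite spectrum of type $2$ with a $v_2$-self map $w$. Suppose that the image of $x\in\pi_*Z$ in $\pi_*LZ$ lifts to $Z\wedge J_k\wedge J_k$ for some $k$. Then for every $\varepsilon>0$ and all large $N$, the class $w^Nx$ has Adams--Novikov filtration at least $N^{1/2-\varepsilon}$.
\end{cor}

\begin{proof}
Choose a Moore ring $F$ and a retraction $\rho\colon Z\wedge F\to Z$. The lift of $x$ comes from a class $y\in\pi_*(Z\wedge P\wedge P)$, for some finite spectrum $P$ mapping to $J_k$. After multiplication by some $v^j$, the composite $P\to J_k\to LF$ lifts to a map $\phi\colon P\to F$, which is null in $R_k\wedge F$. For large $N$ we then have
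$$v^{N+2j}(x\wedge1)=(Z\wedge v^N\phi^2)(y)\in\pi_*(Z\wedge F).$$
Now $y$ is represented in $\pi_{n,n-b}(\nu Z\wedge\nu P\wedge\nu P)$ for some $n$ and $b$. By Theorem \ref{growth}, the displayed class has filtration at least $N^{1/2-\varepsilon}-b$. The result follows because $\rho$ intertwines a power of $v$ with a power of $w$, because $w$ does not lower filtration, and because $\varepsilon$ is arbitrary.
\end{proof}

\begin{rem}
The hypothesis holds if $x$ dies in the cyclotomic completion of $LZ$, that is, in its localization with respect to $R_\infty=\colim R_k$. Indeed, the cofiber of $\colim_k Z\wedge J_k\wedge J_k\to LZ$ is an extension of two $R_\infty$-modules, hence is local.
\end{rem}

The proof of Theorem \ref{growth} uses the following measure of torsion. For $Y\in\Syn$, let $\ord Y$ be the least $n$ such that $v^n$ is null on $\nu F\wedge Y$. This is subadditive in cofiber sequences. The ring $\nu F\wedge O$ is connective and $2$-truncated, so $v-v_2^d$ is nilpotent in its homotopy. As $p=0$ there, we may replace $v$ by a power and assume that $v=v_2^d$ in $\nu F\wedge O$. Then an $O$-module killed by $v_2^n$ has $\ord\le n$.

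We also use spectra with an action of the circle $\T$, meaning functors from $B\T$ to spectra. Let $\lambda$ be the standard character. For a character $\mu$, let $a(\mu)\colon S^{-\mu}\to\one$ be the Euler class, whose cofiber is $DS(\mu)_+$. Put $\cL=S^{-\lambda}$ and $a=a(\lambda)$, so that $\one/a^m$ is the commutative algebra $DS(m\lambda)_+$. We identify $G_k$ with the subgroup of order $p^k$ in $\T$.

The lemmas used in the proof are collected in Section \ref{lemmas}.

\begin{proof}[Proof of Theorem \ref{growth}]
Fix a small $\delta>0$ and let $k$ be large. Put
$$G=G_k,\qquad \mu=\lambda^{p^{k-k_0}},\qquad H=\ker(\mu)\subset G,\qquad r=\lceil p^{(2-\delta)(k-k_0)}\rceil.$$
Let $A$, $W$ and $\kappa_k=\mathrm{const}\cdot k^2p^{2k}$ be as in Lemmas \ref{poles}--\ref{lattice}, and $E$, $t$, $e_0$ as in Lemma \ref{model}. Proposition \ref{lift} gives maps of rings
$$A^0/A^r\to\Lambda\to Q,$$
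an action of $G$ on the $\Lambda$-algebra $Q$, and a lift $e\in\pi_{**}(\nu E\wedge Q^{hH})$ of $e_0$. We write $\phi$ for $\nu\phi$. Call a map to a $\nu F$-module \emph{small} if it is killed by $v^n$ with $n\le \mathrm{const}\cdot\kappa_kr$, where the constant does not depend on $k$.

First, $\phi$ is small in $\nu F\wedge Q^{hH}$. Since $\phi\cdot t(e)=0$, it lifts to the fiber of right multiplication by $t(e)$ on this ring. The filtration of $Q$ has $r$ layers, and on each of them $t(e)$ acts through $t(e_0)$, which divides a fixed power $v^c$. So the fiber on each layer is killed by $v^{2c}$, and the whole fiber is killed by $v^{2cr}$.

Second, $\phi^2$ is small in $\nu F\wedge Q^{hG}$. Let $Y$ be the spectrum of maps from $\one$ to $\nu F\wedge A^0/A^r$. It receives a unital map from the connective spectrum $F$. It is $(r+1)$-truncated, by Lemma \ref{adic} and because $\nu F$ is built from cells $\Sigma^i\nu\sph^n$ with $0\le i\le 2$. By Lemma \ref{euler}, $a(\mu)$ is divisible by $a^r$ over $F$. Its image in $Y$ therefore comes from
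$$\pi_0(S^{\mu-r\lambda}\wedge Y)^{hG},$$
which is zero since $2-2r+r+1<0$. Hence $a(\mu)$ is $G$-equivariantly null in the ring $\nu F\wedge Q$, and
$$\nu F\wedge Q\to\nu F\wedge Q\wedge DS(\mu)_+$$
has an equivariant retraction. The $G$-space $S(\mu)$ has two cells, both of type $G/H$. So the homotopy fixed points of the target form an extension of two shifts of $\nu F\wedge Q^{hH}$. Multiplication by $v^n\phi$ is null on each of these, with $n$ as in the first step. Thus $(v^n\phi)^2$ is null in $\nu F\wedge Q^{hG}$.

Third, the fiber of $\Lambda\to Q^{hG}$ has a filtration whose $r$ layers are the fibers of the maps $\gr^i\Lambda\to(O_k\wedge_O\gr^i\Lambda)^{hG}$. By Lemma \ref{lattice}(2) it has $\ord\le\kappa_kr$. So $\phi^2$ is small in $\nu F\wedge\Lambda$. By Lemma \ref{rees}(3) it is small in $\nu F\wedge (A^0/A^r)\wedge W_j$ for some $j\le 9\kappa_kr$. By Lemma \ref{poles}(2) it is small in $\nu F\wedge A^0/A^r$. By Lemma \ref{adic} it is small in $\nu F/\tau^{\lfloor r/\ell\rfloor}$, for a constant $\ell$.

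For large $k$ we have $\mathrm{const}\cdot\kappa_kr\le p^{4k}$. Given $N$, choose $k$ with $p^{4k}\le N<p^{4k+4}$. Then $v^N\phi^2$ is divisible by $\tau^{\lfloor r/\ell\rfloor}$, and $r$ is at least a constant multiple of $N^{1/2-\delta/4}$.
\end{proof}

\subsection{The Lemmas}\label{lemmas}

The first lemma constructs a ring of series whose $i$-th term may have a pole of order $j(i)$. We use it in $\Syn$ here, and in spectra with a circle action in Section \ref{spheresec}.

\begin{lem}\label{rees}
In a presentably symmetric monoidal stable quasicategory, let $A^\bullet$ be a decreasingly filtered $\E_m$-algebra and $W_\bullet$ an increasingly filtered $\E_m$-algebra with $W_0=\one$. Let $j\colon\mathbb{N}\to\mathbb{N}$ be strictly increasing, with $j(0)=0$ and $j(i)+j(i')\le j(i+i')$. Then there is a map of filtered $\E_m$-algebras $A^\bullet\to\Lambda_j^\bullet$, natural in $A$ and $j$, with the following properties.
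\begin{enumerate}
\item $\gr^i\Lambda_j\simeq\gr^iA\wedge W_{j(i)}$.
\item The map $A^i\to\Lambda_j^i$ factors through $A^i\wedge W_{j(i)}$.
\item There is a map $\Lambda_j^0/\Lambda_j^r\to (A^0/A^r)\wedge W_{j(r-1)}$ under $A^0/A^r$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the poset of pairs $(i,b)$ with $0\le b\le j(i)$, with an arrow $(i,b)\to(i',b')$ when $i\ge i'$ and $b\le b'$. It is symmetric monoidal under addition, and $(i,b)\mapsto A^i\wedge W_b$ is a lax $\E_m$-monoidal functor on it. Let $\Lambda_j$ be its operadic left Kan extension along the symmetric monoidal functor $(i,b)\mapsto i$. By cofinality, $\Lambda_j^i$ is the colimit of the zigzag
$$A^i\wedge W_{j(i)}\leftarrow A^{i+1}\wedge W_{j(i)}\to A^{i+1}\wedge W_{j(i+1)}\leftarrow\cdots.$$
This gives (1) and (2). By (1), replacing $A$ with $A/A^r$ does not change $\Lambda_j^0/\Lambda_j^r$. The zigzag then terminates, and its terms map compatibly to $(A^0/A^r)\wedge W_{j(r-1)}$.
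\end{proof}

\begin{lem}\label{poles}
There is an increasingly filtered $\E_2$-algebra $W_\bullet$ in $\Syn$, with $W_0=\one$, such that:
\begin{enumerate}
\item the $O$-module map $O\wedge W_j\to O\wedge W_{j+1}$ is divisible by $v_2$;
\item $\ord(W_j/W_0)\le 3j$.
\end{enumerate}
\end{lem}

\begin{proof}
The commutative algebra $K=O/v_2$ is dualizable in $\Syn$. Let $W$ be the versal $\E_2$-algebra whose characteristic is the dual $DK\to\one$ of the unit. The unit of $K$ lifts to $K\wedge DK$, so it is null in $K\wedge W_1$. Thus $O\to O\wedge W_1$ is divisible by $v_2$. The map in (1) is multiplication by this class, which proves (1).

For (2), make the same construction in the universal example. This is the quasicategory of functors from finite sets and injections to spectra, which is freely generated by an object $U$ with a map $U\to\one$. The mapping spectra between the objects $U^{\wedge i}$ are suspension spectra of sets, so they are connective. The layer $W_i/W_{i-1}$ is
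$$\bigl(\mathrm{Conf}_i(\mathbb{R}^2)_+\wedge(\Sigma U)^{\wedge i}\bigr)_{h\Sigma_i}.$$
As $\Sigma_i$ acts freely on the $2i$-manifold $\mathrm{Conf}_i(\mathbb{R}^2)$, this is built from cells $\Sigma^nU^{\wedge i}$ with $i\le n\le 3i$. By connectivity, $[\Sigma^{n-1}U^{\wedge i},\Sigma^{n'}U^{\wedge i'}]=0$ for $n'\ge n$. So the cells of $W_j/W_0$ can be attached in order of increasing $n$. This gives a filtration with at most $3j$ layers, each of the form $U\wedge Y$. Its image in $\Syn$ has layers $DK\wedge Y$. These are $K$-modules, so they have $\ord\le1$.
\end{proof}

\begin{lem}\label{adic}
There is a decreasingly filtered commutative algebra $A^\bullet$ in $\Syn$ such that $\gr^0A=O$ and $A^0/A^r$ is $(r-1)$-truncated. There is a constant $\ell$ such that $\nu F\to\nu F/\tau^s$ factors through $\nu F\wedge A^0/A^r$ whenever $r\ge\ell s$.
\end{lem}

\begin{proof}
Using truncations for the $t$-structure, put $A^i=\Tot(\tau_{\ge i}O^{\wedge\bullet+1})$. The cosimplicial object $\pi_0^\heartsuit O^{\wedge\bullet+1}$ is constant at $O$, and $A^0/A^r=\Tot(\tau_{<r}O^{\wedge\bullet+1})$. This gives the first sentence.

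The object $O=\one/(\tau,p,v_1)$ is built from cells $\Sigma^i\nu\sph^n$ with $0\le i\le4$, so $O^{\wedge b+1}$ is $4b$-truncated. For $4b<r$ we get a unital map from $A^0/A^r$ to $\Tot_bO^{\wedge\bullet+1}$. The latter is the cofiber of $I^{\wedge b+1}\to\one$, where $I=\fib(\one\to O)$ (Section 2 of \cite{mnn}). Choose $n$ with $(p,v_1)^nBP_*F=0$. Then $\nu F/\tau^s$ has a filtration by $ns$ layers which are $O$-modules, so $I^{\wedge ns}\wedge\nu F\to\nu F/\tau^s$ is null. We may take $\ell=4n$.
\end{proof}

Next we bound the ramification of the cyclotomic tower. Put $B_k=BP_*(R_k\wedge F)/(p,v_1)$, and let $O_k$ be the integral closure of $O$ in $B_k$. The ring $BP_*BP/(p,v_1)$ is polynomial over $O$ through either unit, and integral closure commutes with polynomial extension. So $O_k$ is a comodule algebra with an action of $G_k$, which we regard as an object of $\Syn$. Let $\Omega_k$ be the bimodule $\fib(O_k\wedge_OO_k\to O_k)$.

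\begin{lem}\label{lattice}
There is a constant such that, with $\kappa_k=\mathrm{const}\cdot k^2p^{2k}$, the following hold for all $k\ge1$ and all $O$-modules $N$ in $\Syn$.
\begin{enumerate}
\item Every $G_k$-equivariant bimodule map $\Omega_k\to O_k\wedge_ON$ is killed by $v_2^{\kappa_k}$.
\item The cofiber of $N\to(O_k\wedge_ON)^{hG_k}$ is killed by $v_2^{\kappa_k}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $G=G_k$ and $q=p^2$. Let $\Gamma$ be the formal group law over $O$ and $\Gamma_0$ the Honda law of height $2$. Let $\mathbb{G}=\mathcal{O}_D^\times\rtimes\widehat{\ints}$ be the Morava stabilizer group and $\Pi$ a uniformizer of $\mathcal{O}_D$. The extension $L_{K(2)}R_k$ is classified by a surjection $\chi\colon\mathbb{G}\to G$ \cite{matgal,csy}. The map $F\wedge R_k\to F\wedge L_{K(2)}R_k$ is a $BP$-equivalence, because $L_2^f\sph\to L_2\sph$ is one (cf.\ \cite{ravloc}). By Morava's change of rings \cite{hov}, $B_k$ is therefore the fixed ring of $\ker\chi$ in the $\mathbb{G}$-torsor over $O[v_2^{-1}]$ which classifies isomorphisms $\Gamma\to\Gamma_0$ over $\overline{\FF}_p$. In particular it is a $G$-Galois extension of $O[v_2^{-1}]$. Let $e\in B_k\otimes_OB_k$ be its separability idempotent.

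Put $m=2k+4$ and $c=2p^m$. We claim that
\begin{itemize}
\item[($*$)] $v_2^c\in\tr(O_k)$, the element $v_2^ce$ comes from $O_k\otimes_OO_k$, and $O_k$ is a finitely presented $O$-module of projective dimension at most $m$.
\end{itemize}
The character $\chi$ kills $p^k$-th powers. Hence it kills $1+p^{k+2}\mathcal{O}_D=1+\Pi^m\mathcal{O}_D$, and factors through
$$\overline{\mathbb{G}}=(\mathcal{O}_D/\Pi^m)^\times\rtimes\mathrm{Gal}(\FF/\FF_p)$$
for a finite field $\FF\supset\FF_q$. An isomorphism $\Gamma\to\Gamma_0$ has the form $\sum^{\Gamma_0}a_ix^{p^i}$ (Appendix A2 of \cite{green}). With Araki's generators, compatibility with the $p$-series reads
$$\sum\nolimits^{\Gamma_0}_{i\ge0}a_i^qx^{p^{i+2}}=\sum\nolimits^{\Gamma_0}_{i\ge0,\,j\ge2}a_iv_j^{p^i}x^{p^{i+j}}.$$
Comparing coefficients of $x^{p^{i+2}}$ gives
$$a_0^{q-1}=v_2,\qquad a_i^q-v_2^{p^i}a_i=f_i\quad(i\ge1),$$
where $f_i$ is a polynomial over $\FF_p$ in $a_0,\dots,a_{i-1},v_2,\dots,v_{i+2}$. Let $S$ be the finite free $O$-algebra obtained from $\FF\otimes O$ by adjoining $a_0,\dots,a_{m-1}$ subject to these equations. Then $S[v_2^{-1}]$ is \'etale of degree $|\overline{\mathbb{G}}|$. The $a_i$ with $i<m$ separate the points in the geometric fibers of the quotient torsor over $\FF$, so $S[v_2^{-1}]$ is the $\overline{\mathbb{G}}$-torsor.

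The derivative of the $i$-th equation divides $v_2^{p^i}$, and $\sum_{i<m}p^i\le p^m$. So $v_2^{p^m}$ times the separability idempotent $e_S$ lies in $S\otimes_OS$. Since $(1\otimes\tr)e_S=1$ and $S$ is faithfully flat, $v_2^{p^m}\in\tr(S)$. Let $\tr'\colon S\to O_k$ be the trace for the kernel of $\overline{\mathbb{G}}\to G$. Summing over coset representatives gives $u\in S$ with $\tr'(u)=v_2^{p^m}$. Now $e=(1\otimes\tr')e_S$, and applying $\tr'(u\cdot-)$ to the first factor shows that $v_2^ce$ comes from $O_k\otimes_OO_k$. Transitivity of traces gives $v_2^c\in\tr(O_k)$. Finally, $S$ and its Galois action are defined over the regular ring $\FF_p[v_2,\dots,v_{m+1}]$, hence so is $O_k$. This proves ($*$).

Writing $v_2^ce=\sum x_i\otimes y_i$, we have $v_2^cz=\sum x_i\tr(y_iz)$ for $z\in O_k$. So $v_2^c\colon O_k\to O_k$ factors through a free $O$-module. Also, $O_k$ has a finite resolution by comodules which are finite free over $O$, and each of these is an iterated extension of shifts of $O$. It follows that $T=O_k\wedge_OO_k$ is bounded, with $\pi_i^\heartsuit T=\mathrm{Tor}_i^O(O_k,O_k)$. These groups vanish for $i>m$. Moreover $v_2^c$ kills them for $i>0$, and kills the $v_2$-power torsion in $\pi_0^\heartsuit T$.

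We prove (1). By the last remark, $v_2^{2c}e$ has a $G$-invariant primitive lift to $\pi_0^\heartsuit T$. As $v_2^{cm}$ kills $\tau_{\ge1}T$, the element $v_2^{c(m+2)}e$ lifts to a class $\tilde e\in\pi_{**}T^{hG}$. Multiplication by $v_2^c\tilde e$ is a natural endomorphism of equivariant $T$-modules. It is zero on each $\pi_i^\heartsuit\Omega_k$, because $e$ kills $\Omega_k[v_2^{-1}]$. So its $(m+1)$-st power is null on $\Omega_k$. On modules restricted from $O_k$ this power is $v_2^{c(m+3)(m+1)}$. This proves (1).

We prove (2). Write $\Delta(N)$ for the cofiber in question; it is an exact functor of $N$. Let $G$ act on the first factor of $T$. The Galois map $T\to\prod_GO_k$ is an equivariant map of $O_k$-algebras. Its fiber $T'$ has homotopy objects in degrees $-1,\dots,m$, all killed by $v_2^c$. If $N$ is an $O_k$-module then $\Delta(N)\simeq(T'\wedge_{O_k}N)^{hG}$, which is killed by $v_2^{c(m+2)}$.

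For general $N$, choose compatible generators $\gamma$ and let $\Theta_k$ be the fiber of $\gamma-1$ on $O_k$. It has $\pi_0^\heartsuit=O$ and $\pi_{-1}^\heartsuit=O_k/(\gamma-1)$. The $G_{k+1}$-trace vanishes on $O_k$, since $p=0$. So the image of $\pi_{-1}^\heartsuit\Theta_k\to\pi_{-1}^\heartsuit\Theta_{k+1}$ lies in the Tate cohomology group $\widehat H^{-1}(G_{k+1};O_{k+1})$. This group is killed by traces, hence by $v_2^{qc}$. Therefore $v_2^{qc}$ times the map $\Theta_k\to\Theta_{k+1}$ lifts to $O$, and the composite $O\to\Theta_k\to O$ is $v_2^{qc}$. Thus $v_2^{qc}$ on $\Delta(N)$ factors through $\Delta(\Theta_k\wedge_ON)$, which is killed by $v_2^{2c(m+2)}$.
\end{proof}

The next lemma extracts from $R_{k_0}$ the finite amount of information that we need.

\begin{lem}\label{model}
In the situation of Theorem \ref{growth} there are a finite $F$-module $E$ with a homotopy associative and commutative nonunital multiplication, a map $t\colon E\to F$ of some degree, an integer $c_0$, and a class $e_0\in\pi_{**}(\nu E\wedge O_{k_0})$, such that:
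\begin{enumerate}
\item $\phi\cdot t\colon P\wedge E\to F$ is null;
\item the multiplication is bilinear for $v^{c_0}$, and $e_0^2=v^{c_0}e_0$;
\item $t(e_0)$ divides a power of $v$ in $\pi_{**}(\nu F\wedge O_{k_0})$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $R=R_{k_0}$ and $B=B_{k_0}$. As $R$ is dualizable, $R\wedge F$ is a compact $T(2)$-local spectrum. It is therefore a retract of $LE$, where $E=F\wedge Y$ for a finite spectrum $Y$. Give $LE$ the multiplication which projects to $R\wedge F$, multiplies, and includes. For large $n$, its product with $v^n$ lifts to $E$. After increasing $n$, the lift is associative, commutative and bilinear for $v^n$, since these are finitely many identities between maps of finite spectra. Replacing $E$ by $\Sigma^{n|v|}E$, we get a multiplication on $E$ for which $R\wedge F$ is a multiplicative retract of $LE$.

The Galois trace gives a map $LE\to R\wedge F\to LF$. Its product with $\phi$ is null, because the trace is $F$-linear and $\phi$ is null in $R\wedge F$. A large $v$-power multiple of it lifts to a map $t$ satisfying (1).

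The object $\nu E\wedge B$ is connective and bounded, and its $\pi_0^\heartsuit$ has $B\otimes_OB$ as a multiplicative retract. The separability idempotent $e$ is a permanent cycle in the Postnikov spectral sequence, since a differential satisfies $(1-2e)de=0$ and $(1-2e)^2=1$. The elements of positive Postnikov filtration form a nilpotent ideal, so $e$ lifts to an idempotent in
$$\pi_{**}(\nu E\wedge B)=\pi_{**}(\nu E\wedge O_{k_0})[v^{-1}].$$
Clearing denominators gives $e_0$ and (2). Since $(\tr\otimes1)e=1$, the class $t(e_0)$ becomes a unit after inverting $v$. This gives (3).
\end{proof}

From now on we enlarge the constant in Lemma \ref{lattice} so that $\kappa_k\ge 2dc_0$.

\begin{prop}\label{lift}
Let $k\ge k_0$ and $r\ge1$. Put $j(0)=0$ and $j(i)=3\kappa_k(3i-1)$ for $i\ge1$. Let $\Lambda=\Lambda_j/\Lambda_j^r$, formed from the algebras of Lemmas \ref{poles} and \ref{adic}. Then there is a filtered associative $\Lambda$-algebra $Q$, with an action of $G_k$, such that $\gr^0Q\simeq O_k$ and
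$$O_k\wedge_O\gr\Lambda\to\gr Q$$
is an equivalence. It can be chosen so that the image of $e_0$ in $\nu E\wedge O_k^{hH}$ lifts to $\nu E\wedge Q^{hH}$, where $H=\ker(G_k\to G_{k_0})$.
\end{prop}

\begin{proof}
We first recall why filtrations give square-zero extensions. Work with filtered objects modulo filtration $i+1$, where $i\ge1$, and let $X$ be an $\E_m$-algebra there. There is a natural pullback square of algebras
$$\begin{array}{ccc} X&\longrightarrow&\gr^0X\\ \downarrow&&\downarrow\\ X/X^i&\longrightarrow&\gr^0X\oplus\Sigma\gr^iX,\end{array}$$
with the last summand in filtration $i$. To construct it, take the pushout of the other three corners. On associated graded algebras, $X/X^i$ is obtained from $X$ by coning off $\gr^iX$ in the top weight. So the pushout is an augmented $\gr^0X$-algebra whose ideal is $\Sigma\gr^iX$, concentrated in weight $i$. Such an algebra is a trivial square-zero extension, and the square is cartesian because its associated graded is.

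We now construct $Q$ by induction on $r$, together with a lift $e$ of $e_0$ satisfying $e^2=v^{c_0}e$. For $r=1$ take $Q=O_k$. Suppose that $Q$ and $e$ are given over $\bar\Lambda=\Lambda_j/\Lambda_j^i$. Write $\kappa=\kappa_k$ and $z=v^{c_0}$.

For $j(i)-3\kappa\le h\le j(i)$, changing the single value $j(i)$ to $h$ preserves the hypotheses of Lemma \ref{rees}. Let $\Lambda(h)$ be the resulting algebra modulo filtration $i+1$. Then
$$\Lambda(h)\simeq\bar\Lambda\times_{O\oplus\Sigma N_h}O,\qquad N_h=\gr^iA\wedge W_h,$$
naturally in $h$. Here $N_h$ is an $O$-module in the ordinary sense, because $A$ is commutative and $W_0=\one$. By Lemma \ref{poles}(1), the map $N_h\to N_{h+\kappa}$ is divisible by $v_2^\kappa$. We start with $h=j(i)-3\kappa$ and raise $h$ by $\kappa$ three times.

\emph{Lifting the algebra.} Put $Q'_h=Q\wedge_{\bar\Lambda}(O\oplus\Sigma N_h)$. Its associated graded is $O_k\wedge_O(O\oplus\Sigma N_h)$. By the first paragraph, $Q_h'\to O_k$ is a square-zero extension of equivariant associative $O$-algebras. It is classified by an equivariant bimodule map
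$$\Omega_k\to O_k\wedge_O\Sigma^2N_h$$
(Theorem 7.3.5.1 of \cite{ha}), naturally in $h$. By Lemma \ref{lattice}(1), this map becomes null when we raise $h$ by $\kappa$. We then choose a section $O_k\to Q'_h$, which induces sections for all larger $h$, and put
$$Q_h=Q\times_{Q'_h}O_k.$$
This is an equivariant $\Lambda(h)$-algebra. It has the required associated graded, as one sees by smashing the pullback square for $\gr\Lambda(h)$ with $O_k$. It is a square-zero extension of $Q$ by the symmetric bimodule $O_k\wedge_ON_h$.

\emph{Lifting the class.} Put $M_h=\nu E\wedge(O_k\wedge_ON_h)^{hH}$. The map $M_h\to M_{h+\kappa}$ is divisible by $z^2$. The obstruction to lifting $e$ to $\nu E\wedge Q_h^{hH}$ is the value $\partial e\in\pi_{**}M_h$ of a derivation. The class $e$ acts on $\pi_{**}M_h$ through $e_0$, in the same way on both sides. From $e^2=ze$ we get $(z-2e_0)\partial e=0$. As $(z-2e_0)^2=z^2$, it follows that $z^2\partial e=0$. After raising $h$ by $\kappa$ a second time, $e$ has a lift $\tilde e$.

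\emph{Restoring the equation.} The error $\tilde e^2-z\tilde e$ comes from $\pi_{**}M_h$. After raising $h$ a third time, it has the form $z^2y$ with $y\in\pi_{**}M_h$. Put $e'=\tilde e+(z-2e_0)y$. Since the ideal has square zero,
$$e'^2-ze'=z^2y-(z-2e_0)^2y=0.$$
Now $h=j(i)$, and the induction is complete.
\end{proof}

It remains to treat Euler classes. The spectrum of $\T$-maps from $\cL^i$ to $\one/a^m$ is dual to a Thom spectrum over $\mathbb{C}P^{m-1}$, and it is $(2(i-m)+2)$-connective. This has the following consequence.
\begin{itemize}
\item[($\dagger$)] Suppose $V$ has an exhaustive increasing filtration whose layers are sums of objects $\Sigma^n\cL^i$ with $n\le2(i-m)$. Then every $\T$-map $V\to\one/a^m$ is null.
\end{itemize}
We also use the nilpotence theorem in the following form, due to Hopkins and Smith (Section 3 of \cite{matnil}). There is a function $f(n)=o(n)$ such that, for every connective spectrum $X$, all elements of $\pi_nX$ of Adams--Novikov filtration at least $f(n)$ are zero.

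\begin{lem}\label{binomial}
Let $\one\to Y$ be a $\T$-map such that $Y$ has finite underlying spectrum and the unit $\one\to BP$ factors through $Y$. Let $m\ge1$ and $U=\fib(\one\to Y\wedge\one/a^m)$. Then for all large $n$ the map $U^{\wedge2n}\to\one$ factors through $a^{mn}$.
\end{lem}

\begin{proof}
Put $I=\fib(\one\to Y)$. Regard $I\to\one$ and $\cL^m\to\one$ as two-step decreasing filtrations of $\one$, and let $X^\bullet$ and $V^\bullet$ be their $2n$-th smash powers. Filtration one of the smash product of the two-step filtrations is $U$. So $U^{\wedge2n}\to\one$ factors through filtration $2n$ of $X\wedge V$. That filtration vanishes in $(X/X^n)\wedge(V/V^n)$, so
$$U^{\wedge2n}\to(\one/X^n)\wedge(\one/V^n)$$
is null. As $\one/a^{mn}$ is a ring, it suffices to show that $X^n\to\one/a^{mn}$ and $V^n\to\one/a^{mn}$ are null.

The object $V^n$ is the colimit of $\cL^{m|S|}$ over the subsets $S\subset\{1,\dots,2n\}$ with $|S|\ge n$. It is built from objects $\Sigma^b\cL^{m|S|}$ with $b\le|S|-n$, so ($\dagger$) applies.

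Similarly, $X^n$ has finite underlying spectrum, of dimension at most a constant multiple of $n$. The map $X^n\to\one/a^{mn}$ is an element of
$$\pi_0(DX^n\wedge\one/a^{mn})^{h\T}.$$
These fixed points are a finite limit, over $\mathbb{C}P^{mn-1}$. They are therefore $(-\mathrm{const}\cdot n)$-connective, and their formation commutes with $BP\wedge-$. Since $I\to\one$ is null after smashing with $BP$, so is each $X^{i+1}\to X^i$. Our element thus has Adams--Novikov filtration at least $n$. It is zero for large $n$ by the nilpotence theorem.
\end{proof}

\begin{lem}\label{euler}
For every $\delta>0$ and all large $i$, the class $a(\lambda^{p^i})$ is divisible over $F$ by $a^r$, where $r=\lceil p^{(2-\delta)i}\rceil$.
\end{lem}

\begin{proof}
Put $a_i=a(\lambda^{p^i})$. Restricting along the power maps of $\T$ allows us to shift the indices in any divisibility among these classes. The $p^b$-th power map $S^\lambda\to S^{\lambda^{p^b}}$ writes $a_b$ as $a$ composed with a map of underlying degree $p^b$. In particular $a_{i+1}$ is divisible by $a_i$. If $p^b=0$ in $F$, that map is null in $\cL\wedge F\wedge\one/a$, so $a_b$ is divisible by $a^2$ over $F$. By iteration, any given power of $a$ divides some $a_b$ over $F$.

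Let $I=(p,v_1)\subset BP_*$. The $p$-series satisfies $[p](x)\in I\cdot(x)+(x^{p^2})$. By induction,
$$[p^l](x)\in\sum_{s=0}^l I^s\cdot\bigl(x^{p^{2(l-s)}}\bigr).$$
So if $I^sBP_*F=0$ and $m=p^{2(l-s)}$, then $a_l$ is null in $BP\wedge F\wedge\one/a^m$. It is then null in $Y\wedge F\wedge\one/a^m$ for a finite skeleton $Y$ of $BP$. By Lemma \ref{binomial}, there is an $n$ such that $a_l^{2n}$ is divisible by $a^{mn}$ over $F$. By iteration, $a_{lj}^{2n}$ is divisible by the $\lfloor m/2\rfloor^j$-th power of $a^{2n}$. If $a^{2n}$ divides $a_b$, the same is true of $a_{lj+b}$. It remains to choose $l$ with $\lfloor m/2\rfloor>p^{(2-\delta)l}$.
\end{proof}

\section{Families in the Sphere}\label{spheresec}

\begin{thm}\label{sphere}
There are a finite spectrum $Z$ of type $2$, a $v_2$-self map $w$ of $Z$, a class $x\in\pi_*Z$ and a map $f\colon Z\to\sph$ such that $fw^Nx\neq0$ for all $N\ge0$. For every $\varepsilon>0$ and all large $N$, the class $fw^Nx$ has Adams--Novikov filtration at least $N^{1/2-\varepsilon}$.
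\end{thm}

\begin{cor}
For every prime $p$ and every $\varepsilon>0$, we have $g(n)\ge n^{1/2-\varepsilon}$ for all large $n$.
\end{cor}

\begin{proof}
The class $fw^Nx$ lies in stem $|x|+N|w|$. As it is nonzero, it is detected on the $E_\infty$-page, in filtration at least $N^{1/2-\varepsilon}$. Take $N=\lfloor(n-|x|)/|w|\rfloor$ and shrink $\varepsilon$.
\end{proof}

We need two constructions. First, Galois descent along $R_k$ \cite{rog,matgal} gives a symmetric monoidal, colimit-preserving functor
$$\Phi_k(V)=\bigl(L(R_k\wedge V)\bigr)^{hG_k}$$
from spectra with a $G_k$-action to $T(2)$-local spectra. We apply it to spectra with a $\T$-action by restriction. It takes $J=\fib(\one\to D(G_k)_+)$ to $J_k$. The $G_k$-maps $a\colon\cL\to\one$ and $J\wedge J\to\one$ factor through each other. Indeed, both cofibers are built from free cells in dimensions $0$ and $-1$, and both maps become null in any object under $\one$ of that form.

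Second, write the fiber of $\sph\to L_1^f\sph$ as the colimit of a sequence $Z_1\to Z_2\to\cdots$ of finite spectra of type $2$. Fix a Moore ring $F$ with its class $v$. Inductively choose $v_2$-self maps $w_\alpha$ of $Z_\alpha$, of degrees $d_\alpha$, such that:
\begin{itemize}
\item $|v|$ divides $d_1$, and $d_\alpha$ divides $d_{\alpha+1}$;
\item $Z_\alpha\to Z_{\alpha+1}$ intertwines a power of $w_\alpha$ with $w_{\alpha+1}$;
\item $w_\alpha\wedge F$ is a power of $Z_\alpha\wedge v$.
\end{itemize}
Let $\mathcal{Z}=\lim\ints/d_\alpha$, a compact group. If $X$ is $T(2)$-local, $w_\alpha$ identifies the groups $\pi_n(Z_\alpha\wedge X)$ as $n$ runs through a residue class modulo $d_\alpha$. So for $n\in\mathcal{Z}$ we may define
$$h_n(X)=\colim_\alpha\pi_n(Z_\alpha\wedge X).$$
For each $n$, the functors $h_{n+i}$ with $i\in\ints$ form a homology theory $h_{n+*}$ on $T(2)$-local spectra, which preserves filtered colimits. Since $\colim Z_\alpha\wedge F\simeq F$, the third condition gives a natural isomorphism
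\begin{equation}\label{mooreiso}
h_{n+*}(F\wedge X)\cong\pi_{n'+*}(F\wedge X),
\end{equation}
where $n'$ is an integer congruent to $n$ modulo $|v|$.

\begin{proof}[Proof of Theorem \ref{sphere}]
Given $k$, $\alpha$, an integer $i$ and a class $y\in\pi_i(Z_\alpha\wedge\Phi_k\cL)$, let $\Sigma(y)$ be the set of $n\in\mathcal{Z}$ such that $n\equiv i\bmod d_\alpha$ and $\Phi_k(a)y$ has nonzero image in $h_n(L\sph)$. This set is closed, because vanishing at the stage $\beta$ depends only on $n$ modulo $d_\beta$. There are only countably many $y$, because $Z_\alpha\wedge\Phi_k\cL$ is compact, hence a retract of the telescope of a finite spectrum.

By Proposition \ref{spherical} below, the integer translates of the sets $\Sigma(y)$ cover $\mathcal{Z}$. By Baire's theorem, some $\Sigma(y)$ has nonempty interior, so it contains a full arithmetic progression of integers. Take $Z=Z_\alpha$, and let $w$ be a power of $w_\alpha$ whose degree is the step of this progression. A suitable $w_\alpha$-power multiple of $\Phi_k(a)y$ lies in a degree belonging to the progression, and lifts to a class $x\in\pi_*Z$ of degree at least $2$. For every $N\ge0$, the class $w^Nx$ has nonzero image in $h_*(L\sph)$, hence in $\pi_*\colim Z_\alpha$.

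The telescope conjecture holds at height one \cite{mah,mil}, so $L_1^f\sph=L_1\sph$. The map $\pi_i\sph\to\pi_iL_1\sph$ is onto for $i\ge3$ (cf.\ Section 8 of \cite{ravloc}). So $\colim Z_\alpha\to\sph$ is injective on homotopy in degrees at least $2$. Letting $f\colon Z\to\sph$ be the structure map, we get $fw^Nx\ne0$. Since $\Phi_k(a)$ factors through $L(J_k\wedge J_k)$, Corollary \ref{family} gives the bound on the filtration.
\end{proof}

\subsection{Untwisting the Euler Class}

Write $\cL'=S^{-\lambda^p}$ and $a'=a(\lambda^p)$, and recall that $a'$ factors through $a$. The first lemma is the only place where we use the failure of the telescope conjecture.

\begin{lem}\label{unbounded}
For each $k$, some power of $\Phi_k(a)$ is null in $LF$. No single power works for all $k$.
\end{lem}

\begin{proof}
The first statement holds because $\colim_i\Phi_k(\cL^{-i})=\Phi_k(S^{\infty\lambda})=0$, and because $\pi_*(F\wedge-)$ preserves filtered colimits of $T(2)$-local spectra.

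By \cite{bhls} (see Section 1.1 there), $L\sph[\omega_{p^\infty}]$ is not faithful: there is a nonzero $T(2)$-local spectrum $X$ whose smash product with it is $T(2)$-acyclic. By Tate vanishing \cite{kuhn}, $R_\infty$ is $T(2)$-locally the homotopy orbits of $L\sph[\omega_{p^\infty}]$ by a finite group. So $R_\infty\wedge X\wedge F=0$, and
$$\colim_kJ_k^{\wedge2n}\wedge X\wedge F\to X\wedge F$$
is an equivalence for every $n$. If $\Phi_k(a)^n$ were null in $LF$ for all $k$, this map would be zero on homotopy groups. That would force $X\wedge F=0$, hence $X=0$.
\end{proof}

We now orient $\lambda^p$ by attaching untwisted cells, along maps which vanish modulo $a$.

\begin{lem}\label{orient}
There is an $\E_1$-ring $C$ with a $\T$-action which has the following properties.
\begin{enumerate}
\item It is the colimit of a sequence $\one=C_0\to C_1\to\cdots$ with $C_j/C_{j-1}\simeq\Sigma^{2j}\one$, and each $C_{j-1}\wedge\one/a\to C_j\wedge\one/a$ has a retraction.
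\item $\cL'\wedge C\simeq\Sigma^{-2}C$ as $C$-modules.
\item Let $K=\fib(\one\to C)$. For every $m$ there is an $n\ge1$ such that $K^{\wedge n}\to\one$ factors through $a^{mn}$.
\end{enumerate}
\end{lem}

\begin{proof}
Atiyah duality gives $S(\lambda)_+\simeq\Sigma DS(\lambda)_+$. The unit thus gives the transfer $t_1\colon\Sigma\one\to S(\lambda)_+$, which has degree $\pm1$ on $H_1$. Let $t_p\colon\Sigma\one\to S(\lambda^p)_+$ be its restriction along the $p$-th power map of $\T$, and let $\pi\colon S(\lambda)\to S(\lambda^p)$ be the $p$-fold cover. Define $\sigma$ to be the composite
$$\Sigma\one\xrightarrow{\,t_p-\pi t_1\,}S(\lambda^p)_+\to\one,$$
and let $C$ be the versal $\E_1$-algebra of characteristic $\sigma$. The two terms of $\sigma$ have the same underlying map, so $\sigma$ is nonequivariantly null. Hence the filtration of $C$ splits on underlying spectra. Smashing with $\one/a=D\T_+$ is coinduction from the underlying spectrum, so (1) follows.

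As $\sigma$ is null in $C$, the map $t_p-\pi t_1$ lifts to $u\colon\Sigma\one\to\Sigma^{-1}S^{\lambda^p}\wedge C$. Its underlying class in $\pi_0C=\ints_{(p)}$ is its degree on $H_1$. This is $\pm1\pm p$, a unit. So $u$ extends to an equivalence $\Sigma^2C\simeq S^{\lambda^p}\wedge C$, which proves (2).

For (3), write $\sigma=a\sigma'$ with $\sigma'\colon\Sigma\one\to\cL$. Let $W$ be the versal $\E_1$-algebra whose characteristic is the adjoint map $\Sigma\cL^{-1}\to\one$. This map is null in $BP$, because $BP^*(\mathbb{C}P^\infty)$ is even. So $W$ maps to $BP$, and each $W_j$ satisfies the hypothesis of Lemma \ref{binomial}.

The map $a$ defines a monoidal functor $S\mapsto\cL^{\wedge S}$ on the opposite of the category of finite linearly ordered sets and order-preserving injections. Its operadic left Kan extension along $S\mapsto|S|$ is a filtered $\E_1$-algebra
$$A^i=\colim_{|S|\ge i}\cL^{\wedge S}.$$
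We have $A^0=\one$, and $a$ lifts to $A^1$. The object $A^i$ is built from objects $\Sigma^b\cL^{|S|}$ with $b\le|S|-i$. By ($\dagger$) there is a unital map $A^0/A^i\to\one/a^i$.

Apply Lemma \ref{rees} to $A$ and $W$, with $j(i)=i$. The class $\sigma'$ is null in $\cL\wedge W_1$, so by part (2) of that lemma $\sigma$ is null in $\Lambda_j^0$. With part (3) we obtain unital maps
$$C\to\Lambda_j^0\to W_{2m-1}\wedge\one/a^{2m}.$$
Thus $K\to\one$ factors through the fiber of the unit of the last object, and (3) follows from Lemma \ref{binomial}.
\end{proof}

\begin{prop}\label{spherical}
For every $n\in\mathcal{Z}$ there is a $k$ such that
$$\Phi_k(a)\colon h_{n+*}(\Phi_k\cL)\to h_{n+*}(L\sph)$$
is nonzero.
\end{prop}

\begin{proof}
We first choose two integers which do not depend on $k$. By Tate vanishing \cite{kuhn},
$$\colim_b\,(S^{b\lambda}\wedge LF)^{hG_1}=(LF)^{tG_1}=0.$$
Since $\one/a'=D(\T/G_1)_+$, some power $a^b$ is therefore divisible by $a'$ over $LF$. By Lemma \ref{orient}(3), there is an $s\ge1$ such that $K^{\wedge s}\to\one$ factors through $a^{5bs}$.

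Suppose that the map in the statement is zero for a given $k$. We will show that $\Phi_k(a)^{4bs}$ is null in $LF$. By Lemma \ref{unbounded} this cannot happen for all $k$.

Write $\mathcal{H}(V)=h_{n+*}(\Phi_kV)$. By hypothesis $\mathcal{H}(\one)\to\mathcal{H}(\one/a)$ is injective. We claim that $\mathcal{H}(C_j)\to\mathcal{H}(C_j\wedge\one/a)$ is injective for all $j$. An element of the kernel maps to zero in $\mathcal{H}(\Sigma^{2j}\one)$, by the hypothesis, so it comes from some $y\in\mathcal{H}(C_{j-1})$. By the retraction in Lemma \ref{orient}(1), $y$ vanishes in $\mathcal{H}(C_{j-1}\wedge\one/a)$. By induction $y=0$, which proves the claim.

Passing to the colimit, we find that $a$, and hence $a'$, induces the zero map into $\mathcal{H}(C)$. By Lemma \ref{orient}(2), each map in the sequence
$$\cL'^4\wedge C\to\cL'^3\wedge C\to\cdots\to C$$
is isomorphic to a suspension of the last one, so each is zero on $\mathcal{H}$. Since $F$ has four cells, the ghost lemma shows that the composite is zero on $\mathcal{H}(F\wedge-)$: each map pushes a class one step down the cell filtration of $F$. By \eqref{mooreiso}, the composite is zero on $\pi_*(F\wedge\Phi_k(-))$. Now $\cL'^4\wedge C$ is a free $C$-module of rank one, and the composite is $C$-linear. It follows that
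$$\Phi_k(\cL'^4\wedge C)\to F\wedge\Phi_k(C)$$
is null. Restricting along the unit of $C$, we see that $\Phi_k(a')^4$ is divisible by $\Phi_k(K\to\one)$ over $LF$.

Take $s$-th powers. By the choice of $s$, the class $\Phi_k(a')^{4s}$ is divisible over $LF$ by $\Phi_k(a)^{5bs}$. By the choice of $b$, it is then divisible by $\Phi_k(a')^{5s}$. By iteration it is divisible by every power of $\Phi_k(a')$, so it is null in $LF$ by the first part of Lemma \ref{unbounded}. As $a^b$ is divisible by $a'$, the class $\Phi_k(a)^{4bs}$ is null in $LF$ as well.
\end{proof}

\end{document}
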